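\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ptop}{\operatorname{p}}
\newcommand{\rest}{\mathord{\upharpoonright}}

\title[Homogeneous compacta and the Grothendieck property]{Homogeneous compacta, the Grothendieck property,\\ and pointwise quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

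\begin{document}

\begin{abstract}
We construct, in ZFC, an infinite homogeneous compactum \(K\) for which \(C(K)\) is a Grothendieck space. In fact every operator on \(C(K)\) is either weakly compact or an isomorphism on a copy of \(\ell_\infty\), every infinite closed subset of \(K\) contains a copy of \(\beta\omega\), and \(K\) can be chosen to map onto any given compactum. Thus homogeneity, which implies the two-disjoint-copies property, does not imply the Josefson--Nissenzweig property: \(C_{\ptop}(K)\) has a quotient isomorphic to \((\ell_\infty)_{\ptop}\) but none isomorphic to \((c_0)_{\ptop}\). In the opposite direction, we prove that the Banach space of continuous functions on an infinite homogeneous compactum is never separably injective. Hence the Frol\'ik--Kunen theorem on the non-homogeneity of compact \(F\)-spaces extends to all compacta with an isomorphic function space, but not to all compacta with the Grothendieck property.
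\end{abstract}

\maketitle

\section{Introduction}

A \emph{compactum} is a non-empty compact Hausdorff space, and a \emph{Stone space} is a zero-dimensional compactum. A compactum is \emph{homogeneous} if its homeomorphism group acts transitively on it. A Banach space is \emph{Grothendieck} if weak-star convergent sequences in its dual converge weakly; see \cite{GK}. We ask whether \(C(K)\) can be Grothendieck for an infinite homogeneous compactum \(K\).

The question is suggested by two criteria for the space \(C_{\ptop}(K)\), that is, \(C(K)\) with the pointwise topology, to have an infinite-dimensional metrisable quotient. The first is the \emph{Josefson--Nissenzweig property}: some sequence of finitely supported measures of norm one on \(K\) is weak-star null. It is equivalent to the existence of a quotient isomorphic to \((c_0)_{\ptop}\) \cite{BKS2019}, where the subscript denotes the topology inherited from \(\mathbb R^\omega\). It fails whenever \(C(K)\) is Grothendieck. The second criterion is a form of symmetry. A space has the \emph{two-disjoint-copies property} (2DCP) if it contains non-empty compact sets \(K_n\), \(n\in\omega\), such that two disjoint copies of \(K_{n+1}\) fit inside \(K_n\). This also yields a metrisable quotient \cite[Theorem~2]{BKS2018}, and K\k{a}kol, Kurka, and \'{S}liwa showed that all infinite locally homogeneous compacta have it \cite[Theorem~6]{KKS}.

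Kania and K\k{a}kol \cite{KK1} tested the second criterion on Talagrand's CH example \cite{Talagrand} of a Grothendieck space \(C(K)\) without a quotient \(\ell_\infty\). Under a diamond principle they produced a version without 2DCP, which is therefore not locally homogeneous, and they asked whether another version can be symmetric enough to have 2DCP. Later they constructed, again under diamond, a compactum for which \(C_{\ptop}(K)\) has no infinite-dimensional separable quotient \cite{KK2}. We study how much symmetry the Grothendieck property itself permits.

The classical examples suggest that it permits little. They are the compact \(F\)-spaces \cite{Grothendieck,Seever}, and no infinite compact \(F\)-space is homogeneous, by work of Frol\'ik and Kunen \cite{Frolik,Kunen1972,Kunen1990}. Weaker forms of symmetry do occur: the remainder \(\beta\omega\setminus\omega\) is homeomorphic to each of its non-empty clopen subsets, and further examples are discussed in \cite{KKS}. On the other side, the usual sources of homogeneous compacta destroy the Grothendieck property. Infinite compact groups and infinite first countable compacta contain non-trivial convergent sequences, and \(C(K\times L)\) has a complemented copy of \(c_0\) whenever \(K\) and \(L\) are infinite \cite{Cembranos}. Nevertheless, the two properties are compatible, and no additional axiom is needed.

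\begin{maintheorem}\label{thm:A}
For every compactum \(L\) there is an infinite homogeneous Stone space \(K\) which maps continuously onto \(L\) and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item Every operator from \(C(K)\) into a Banach space is either weakly compact or an isomorphism on a subspace isomorphic to \(\ell_\infty\). In particular, \(C(K)\) is a Grothendieck space.
\item Every infinite subset of \(K\) contains a countable set whose closure is homeomorphic to \(\beta\omega\) and is a retract of \(K\).
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{cor:pointwise}
There is an infinite homogeneous compactum \(K\) without the Josefson--Nissenzweig property. The space \(C_{\ptop}(K)\) has a quotient isomorphic to \((\ell_\infty)_{\ptop}\), but admits no continuous linear surjection onto \((c_0)_{\ptop}\).
\end{corollary}

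\begin{proof}
Take \(K\) from Theorem~\ref{thm:A}. Restriction to a copy of \(\beta\omega\) is a quotient map of \(C_{\ptop}(K)\) onto \(C_{\ptop}(\beta\omega)\), and the latter space has a quotient isomorphic to \((\ell_\infty)_{\ptop}\) by \cite[Theorem~1]{BKS2018}. As in \cite{KK1}, a continuous linear surjection \(C_{\ptop}(K)\to(c_0)_{\ptop}\) has closed graph for the norm topologies, and so is a bounded surjection \(C(K)\to c_0\). Such an operator is neither weakly compact nor an isomorphism on a copy of \(\ell_\infty\), contrary to (i).
\end{proof}

Two purely topological consequences should be recorded. The space \(K\) has no non-trivial convergent sequence, whereas W.~Rudin asked whether every infinite homogeneous compactum has one. Since \(L\) is arbitrary, the cellularity of \(K\) can exceed the continuum, which answers a question of van Douwen. For both questions see \cite{Kunen1990,AvM}. Statement (i) asks for more than the absence of convergent sequences of points, because it concerns all bounded sequences of signed measures.

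Property (i) is the one which Rosenthal \cite{Rosenthal} established for injective spaces. It is therefore natural to ask whether \(C(K)\) can also share their extension properties. A Banach space \(E\) is \emph{separably injective} if every operator into \(E\) from a subspace of a separable Banach space extends to the whole space. This property passes to isomorphic copies and to complemented subspaces, and \(C(S)\) has it for every compact \(F\)-space \(S\) \cite[Chapter~2]{ACCGM}. Here homogeneity is an obstruction.

\begin{maintheorem}\label{thm:B}
If \(K\) is an infinite homogeneous compactum, then \(C(K)\) is not separably injective. In particular, \(C(K)\) is not isomorphic to a complemented subspace of \(C(S)\) for any compact \(F\)-space \(S\).
\end{maintheorem}

Like Talagrand's compactum, the space of Theorem~\ref{thm:A} is an inverse limit of length \(\omega_1\). It is not a realisation of his scheme, however. Its stages are large, and Remark~\ref{rem:CH} shows that under CH no realisation of that scheme is homogeneous. The successor step also has to be different. Splitting a stage along two closed sets produces points of different kinds, whereas we need every homeomorphism of a stage to lift, with an arbitrary prescribed value at one point.

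Call a continuous surjection \(p\colon Y\to X\) \emph{fibre-transitive} if, whenever \(p(y)=p(y')\), there is a homeomorphism \(g\) of \(Y\) with \(pg=p\) and \(g(y)=y'\). Write \(\omega+1=\omega\cup\{\infty\}\). Fix, for the whole paper, infinite sets
\[
        a_\gamma\subseteq\omega\qquad(\gamma<\omega_1)
\]
with pairwise finite intersections, each of which is a union of pairs \(\{2n,2n+1\}\). All successor steps are obtained from the following single map.

\begin{maintheorem}\label{thm:C}
There are a Stone space \(Y\), a fibre-transitive map \(p\colon Y\to\omega+1\), and continuous maps \(\rho_\gamma\colon Y\to\beta\omega\), \(\gamma<\omega_1\), with the following property. For every \(n\in\omega\) and every \(y\in p^{-1}(n)\) there is at most one \(\gamma\) such that
\[
        n\in a_\gamma\qquad\text{and}\qquad\rho_\gamma(y)\neq n .
\]
\end{maintheorem}

The allowance of one exception is essential. Without it, different points over \(\infty\) could be approached only through different sets of fibres, and \(p\) could not be fibre-transitive. On the other hand, the exceptional sets for different \(\gamma\) are disjoint, so a given measure sees only countably many of them. For all remaining \(\gamma\), the map \(\rho_\gamma\) separates the fibres indexed by \(a_\gamma\) almost everywhere, and this yields the Grothendieck property.

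Sections~\ref{sec:absorption}--\ref{sec:successor} prove Theorem~\ref{thm:C}. Theorem~\ref{thm:A} is deduced in Section~\ref{sec:limit}, and Theorem~\ref{thm:B} is proved in Section~\ref{sec:injective}. Scalars are real and operators are bounded and linear.

\section{Absorption of pointed Stone spaces}\label{sec:absorption}

We shall need homogeneous spaces having \(\beta\kappa\) as a factor, for suitable cardinals \(\kappa\). The following general statement provides them.

\begin{proposition}\label{prop:factor}
For every Stone space \(F\) there is a Stone space \(H\) such that \(F\times H\) is homogeneous.
\end{proposition}

The closest earlier results are Uspenskii's theorem that every space is a factor of a homogeneous space, which need not be compact \cite{Uspenskii}, and the theorem of Dow and Pearl that \(F^\omega\) is homogeneous when \(F\) is zero-dimensional and first countable \cite{DowPearl}. By an example of Motorov, Proposition~\ref{prop:factor} fails for general compacta; see \cite{AvM}. The last step of our proof is the familiar decomposition method of Eilenberg and Pe\l czy\'nski.

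We write \((X,x)\cong(X',x')\) if some homeomorphism of \(X\) onto \(X'\) sends \(x\) to \(x'\). Products of pointed spaces are pointed coordinatewise.

\begin{lemma}\label{lem:gadget}
Let \(F\) be a Stone space and let \(y\in F\). There is a Stone space \(G=G(F,y)\) such that for every \(g\in G\) there is a pointed Stone space \((R,r)\) with
\[
        (G,g)\cong(F,y)\times(R,r).
\]
\end{lemma}

\begin{proof}
We construct \(G\) with many product decompositions, and arrange that at each point one of the \(F\)-coordinates equals \(y\).

Let \((C_\xi)_{\xi<\kappa}\) list the clopen subsets of \(F\) which do not contain \(y\), and put \(I=\{0,1\}^\kappa\). For distinct \(i,k\in I\) let \(C_{ik}=C_{ki}=C_\xi\), where \(\xi\) is the first place at which \(i\) and \(k\) differ. Let \(\chi_{ik}\) be the indicator function of \(C_{ik}\). Let \(\Lambda\) be the group of finitely supported functions \(I\to\mathbb Z\), with its standard basis \((e_i)_{i\in I}\), and put
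\[
        \Omega=F^{I\times\Lambda}.
\]

\emph{Step 1: the product decompositions.}
For \(i\in I\), \(a\in F\), and \(w\in\Omega\), define \(\tau_i^aw\in\Omega\) by
\[
        (\tau_i^aw)(k,q)=
        \begin{cases}
        a,& k=i,\ q=0,\\
        w(i,q),& k=i,\ q\neq0,\\
        w(k,q-d_ke_i),& k\neq i,
        \end{cases}
        \qquad\text{where}\quad d_k=\chi_{ik}(a)-\chi_{ik}\bigl(w(i,0)\bigr).
\]
Thus one entry of row \(i\) is overwritten, and every other row \(k\) is translated by \(d_ke_i\). Each \(d_k\) is a locally constant function of \((a,w)\), so \((a,w)\mapsto\tau_i^aw\) is continuous. Translations add, and therefore
\begin{equation}\label{eq:flat}
        \tau_i^a\tau_i^bw=\tau_i^aw,
        \qquad
        \tau_i^{w(i,0)}w=w .
\end{equation}

Let \(G_0\) consist of the points obtained from the constant function \(y\) by finitely many maps \(\tau_i^a\), and let \(G\) be the closure of \(G_0\) in \(\Omega\). Then \(G\) is a Stone space invariant under all the \(\tau_i^a\). For \(i\in I\) put \(R_i=\{w\in G:w(i,0)=y\}\). By \eqref{eq:flat}, the map
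\begin{equation}\label{eq:product}
        G\longrightarrow F\times R_i,
        \qquad
        w\longmapsto\bigl(w(i,0),\tau_i^yw\bigr),
\end{equation}
is a homeomorphism, with inverse \((a,w)\mapsto\tau_i^aw\).

\emph{Step 2: an exclusion rule.}
We claim that, for \(w\in G\) and distinct \(i,k\in I\),
\begin{equation}\label{eq:exclusion}
        w(i,0)\notin C_{ik}\quad\text{or}\quad w(k,0)\notin C_{ik}.
\end{equation}
This is a closed condition, so it suffices to consider \(w\in G_0\). Put
\[
        P=\{p\in\Lambda:w(i,p)\in C_{ik}\},
        \qquad
        Q=\{q\in\Lambda:w(k,q)\in C_{ik}\}.
\]
We prove, by induction on the number of maps used to reach \(w\), that \(P\) and \(Q\) are finite and that their disjoint union has a linear order \(\prec\) for which
\begin{equation}\label{eq:stack}
        p(k)=\bigl|\{q\in Q:p\prec q\}\bigr|\quad(p\in P),
        \qquad
        q(i)=\bigl|\{p\in P:q\prec p\}\bigr|\quad(q\in Q).
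\end{equation}
For the constant function both sets are empty. A map \(\tau_l^a\) with \(l\neq i,k\) translates \(P\) and \(Q\) by multiples of \(e_l\). It does not alter the coordinates appearing in \eqref{eq:stack}, so we carry the order along. For a map \(\tau_i^a\) there are three cases.
\begin{itemize}[leftmargin=2em]
\item If \(d_k=0\), then \(P\) and \(Q\) do not change.
\item If \(d_k=1\), then \(0\) is added to \(P\), and \(Q\) is translated by \(e_i\). Make the new element the largest. No element of \(Q\) lies above it, and each element of \(Q\) acquires one more element of \(P\) above it.
\item If \(d_k=-1\), then \(0\) is removed from \(P\), and \(Q\) is translated by \(-e_i\). By \eqref{eq:stack}, the removed element lay above every element of \(Q\). Hence each element of \(Q\) loses exactly one element of \(P\) above it.
\end{itemize}
In each case \eqref{eq:stack} is preserved. The maps \(\tau_k^a\) are treated symmetrically, which completes the induction. If \(0\) belonged to both \(P\) and \(Q\), then by \eqref{eq:stack} neither of its two copies would lie above the other. This is impossible, and \eqref{eq:exclusion} follows.

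\emph{Step 3: a coordinate equal to \(y\).}
Fix \(g\in G\). We define \(i\in I\) recursively. Given \(i\rest\xi\), let
\[
        J_\xi=\{k\in I:k\rest\xi=i\rest\xi,\ g(k,0)\in C_\xi\}.
\]
Two members of \(J_\xi\) with different values at \(\xi\) would contradict \eqref{eq:exclusion}. We can therefore choose \(i(\xi)\) different from \(k(\xi)\) for every \(k\in J_\xi\). The resulting \(i\) lies in no \(J_\xi\), so \(g(i,0)\) lies in no \(C_\xi\). Hence \(g(i,0)=y\), and \eqref{eq:product} gives \((G,g)\cong(F,y)\times(R_i,g)\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
Put \(F_0=F\) and
\[
        F_{n+1}=\prod_{y\in F_n}G(F_n,y)^\omega .
\]
Let \(y\in F_n\) and \(g\in F_{n+1}\). By Lemma~\ref{lem:gadget}, the pointed space \((F_{n+1},g)\) has \((F_n,y)^\omega\) as a factor. Consequently
\begin{equation}\label{eq:absorb}
        (F_{n+1},g)\cong(F_n,y)\times(F_{n+1},g).
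\end{equation}
Let \(X=\prod_{n\in\omega}F_n\), and take \(x,x'\in X\). Applying \eqref{eq:absorb} for every \(n\), we obtain
\[
        (X,x)\cong(F_0,x_0)\times\prod_{n\in\omega}\bigl((F_n,x'_n)\times(F_{n+1},x_{n+1})\bigr)
        \cong(X,x)\times(X,x').
\]
By symmetry the last space is also homeomorphic, as a pointed space, to \((X,x')\). Thus \(X\) is homogeneous, and \(H=\prod_{n\geqslant1}F_n\) is as required.
\end{proof}

\section{The limit fibre and its approximate symmetries}\label{sec:fibre}

We now describe the fibre \(Z\) over \(\infty\) in Theorem~\ref{thm:C}, together with closed sets \(Z_n\subseteq Z\) which will be covered by the other fibres.

By Proposition~\ref{prop:factor}, fix a Stone space \(H\) such that
\[
        F=\beta\omega\times\{0,1\}\times H
\]
is homogeneous. For \(M\subseteq\omega\) let \(\overline M\) be its closure in \(\beta\omega\), and define clopen subsets of \(F\) by
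\[
        D(M)=\overline M\times\{0\}\times H,
        \qquad
        D_n=D(\{n\}).
\]
Let \(\Gamma\) be the family of finite subsets of \(\omega_1\). For \(s\in\Gamma\) write \(a_s=\bigcup_{\gamma\in s}a_\gamma\). Put
\[
        Z=F^{\Gamma\times\{0,1\}}.
\]
For \(z\in Z\) and \(n\in\omega\), the set of exceptions of \(z\) at level \(n\) is
\[
        N_n(z)=\bigl\{\gamma<\omega_1:
        n\in a_\gamma,\text{ and }z(s,i)\notin D_n\text{ for some }(s,i)\text{ with }\gamma\in s\bigr\}.
\]
Let
\begin{equation}\label{eq:Zn}
        Z_n=\{z\in Z:|N_n(z)|\leqslant1\}.
\end{equation}
For each \(\gamma\) the condition \(\gamma\in N_n(z)\) is open, so \(Z_n\) is closed. It is non-empty, since it contains every point with all coordinates in \(D_n\).

A homeomorphism \(h\) of \(Z\) is \emph{approximable} if there are functions \(u_n\colon Z_n\to Z_n\), not necessarily continuous, such that for every clopen \(C\subseteq Z\) and all but finitely many \(n\),
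\begin{equation}\label{eq:approx}
        u_n(z)\in C\iff h(z)\in C\qquad(z\in Z_n).
\end{equation}
A clopen set depends on finitely many coordinates. Hence \eqref{eq:approx} holds provided that each fixed coordinate of \(u_n\) agrees on \(Z_n\) with that of \(h\) for all but finitely many \(n\).

If \((u_n)\) and \((u'_n)\) approximate \(h\) and \(h'\), then \((u_nu'_n)\) approximates \(hh'\): apply \eqref{eq:approx} first to \(C\) and then to \(h^{-1}[C]\). Thus
\[
        \mathcal G=\{h:h\text{ and }h^{-1}\text{ are approximable}\}
\]
is a group. The next two lemmas supply the elements of \(\mathcal G\) that we need.

\begin{lemma}\label{lem:flip}
Let \(t\in\Gamma\). Let \(\varphi\) be the involution of \(F\) which changes the middle coordinate on \(\overline{a_t}\times\{0,1\}\times H\) and is the identity elsewhere. Then the map \(h\) which applies \(\varphi\) to every coordinate of \(Z\) belongs to \(\mathcal G\).
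\end{lemma}

\begin{proof}
Since \(h=h^{-1}\), it suffices to approximate \(h\). If \(n\notin a_t\), then \(\varphi[D_n]=D_n\). Hence \(h\) preserves \(Z_n\), and we let \(u_n\) be its restriction.

If \(n\in a_t\), choose \(\delta\in t\) with \(n\in a_\delta\). Obtain \(u_n(z)\) from \(h(z)\) by putting a fixed point of \(D_n\) in every coordinate \((s,i)\) for which \(n\in a_{s\setminus\{\delta\}}\). Then \(N_n(u_n(z))\subseteq\{\delta\}\), so \(u_n(z)\in Z_n\).

A given coordinate \((s,i)\) is overwritten only if \(n\in a_\gamma\cap a_\delta\) for some distinct \(\gamma\in s\) and \(\delta\in t\). There are only finitely many such \(n\).
\end{proof}

\begin{lemma}\label{lem:control}
Let \(i\in\{0,1\}\). For each \(s\in\Gamma\) choose \(s'\in\Gamma\) with \(s\subseteq s'\), and a homeomorphism \(\psi_s\) of \(F\). Define \(h\colon Z\to Z\) by \(h(z)(s,i)=z(s,i)\) and
\[
        h(z)(s,1-i)=
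        \begin{cases}
        \psi_s\bigl(z(s,1-i)\bigr),& z(s',i)\notin D(a_s),\\
        z(s,1-i),& z(s',i)\in D(a_s).
        \end{cases}
\]
Then \(h\in\mathcal G\).
\end{lemma}

\begin{proof}
The sets \(D(a_s)\) are clopen, so \(h\) is continuous. The coordinates which decide between the two cases are not moved. Hence \(h\) has an inverse of the same form, with \(\psi_s^{-1}\) in place of \(\psi_s\). It is therefore enough to prove that \(h[Z_n]\subseteq Z_n\), for then we may take \(u_n=h\rest Z_n\).

We show that \(N_n(h(z))\subseteq N_n(z)\). Let \(\gamma\in N_n(h(z))\), and choose a coordinate witnessing this. If \(z\) and \(h(z)\) agree there, then \(\gamma\in N_n(z)\). Otherwise the coordinate is \((s,1-i)\), where \(\gamma\in s\) and \(z(s',i)\notin D(a_s)\). Since \(n\in a_\gamma\subseteq a_s\), we have \(z(s',i)\notin D_n\). As \(\gamma\in s'\), the coordinate \((s',i)\) witnesses that \(\gamma\in N_n(z)\).
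\end{proof}

\begin{proposition}\label{prop:transitive}
The group \(\mathcal G\) acts transitively on \(Z\).
\end{proposition}

\begin{proof}
Fix \(b\in F\setminus D(\omega)\). We move an arbitrary \(z\in Z\) to the constant function \(b\). For \(i\in\{0,1\}\), say that \(z\) is \emph{\(i\)-free} if for every \(s\in\Gamma\) there is \(s'\supseteq s\) with \(z(s',i)\notin D(a_s)\).

Suppose first that \(z\) is \(0\)-free. Use these sets \(s'\) in Lemma~\ref{lem:control} with \(i=0\), and use homogeneity of \(F\) to choose \(\psi_s\) with \(\psi_s(z(s,1))=b\). The image of \(z\) has all coordinates \((s,1)\) equal to \(b\), so it is \(1\)-free. A second application of the lemma, with \(i=1\), makes all coordinates \((s,0)\) equal to \(b\) as well.

Suppose next that \(z\) is not \(0\)-free. Then there is \(t\in\Gamma\) such that \(z(s,0)\in D(a_t)\) for every \(s\supseteq t\). The map of Lemma~\ref{lem:flip} for this \(t\) sends all these coordinates outside \(D(\omega)\). The resulting point is \(0\)-free, as witnessed by \(s'=s\cup t\), and the first case applies.
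\end{proof}

\section{The fibre-transitive map}\label{sec:successor}

The approximations \(u_n\) need be neither continuous nor bijective. We turn them into homeomorphisms by covering each \(Z_n\) with the \v{C}ech--Stone compactification of a large discrete set.

Let \(\kappa=|Z|\), and give \(S_n=Z_n\times\kappa\) the discrete topology. Each \(S_n\) has cardinality \(\kappa\). By Proposition~\ref{prop:factor}, there is a Stone space \(H'\) for which all the spaces
\[
        Y_n=\beta S_n\times H'
\]
are homogeneous. Since \(Z_n\) is compact, the projection \(S_n\to Z_n\) extends continuously over \(\beta S_n\). Composing with the projection of \(Y_n\) onto \(\beta S_n\) gives a continuous map \(e_n\colon Y_n\to Z_n\).

Let \(Y\) be the disjoint union of \(Z\) and the sets \(Y_n\). Define \(p\colon Y\to\omega+1\) and \(e\colon Y\to Z\) by
\[
        p=n\text{ and }e=e_n\text{ on }Y_n,
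        \qquad
        p=\infty\text{ and }e=\mathrm{id}\text{ on }Z.
\]
As a base for the topology of \(Y\), take the clopen subsets of the spaces \(Y_n\) together with the sets
\begin{equation}\label{eq:basic}
        e^{-1}[C]\setminus\bigcup_{n<m}Y_n
        \qquad(C\subseteq Z\text{ clopen},\ m\in\omega).
\end{equation}
All these sets are closed as well as open, they separate points, and they induce the original topologies on \(Z\) and on each \(Y_n\). Finitely many sets of the form \eqref{eq:basic} which cover \(Z\) also cover all but finitely many \(Y_n\), so \(Y\) is compact. Thus \(Y\) is a Stone space, and \(p\) and \(e\) are continuous.

\begin{lemma}\label{lem:extend}
Every \(h\in\mathcal G\) extends to a homeomorphism \(g\) of \(Y\) with \(pg=p\).
\end{lemma}

\begin{proof}
Let \((u_n)\) and \((v_n)\) approximate \(h\) and \(h^{-1}\), and put
\[
        R_n=\{(z,u_n(z)):z\in Z_n\}\cup\{(v_n(z),z):z\in Z_n\}.
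\]
Let \(C\subseteq Z\) be clopen. Apply \eqref{eq:approx} to \(h\) and \(C\), and to \(h^{-1}\) and \(h^{-1}[C]\). For all but finitely many \(n\) this gives
\begin{equation}\label{eq:relation}
        z'\in C\iff z\in h^{-1}[C]
        \qquad\bigl((z,z')\in R_n\bigr).
\end{equation}

Both projections of \(R_n\) map onto \(Z_n\), and their fibres have cardinality at most \(\kappa\). Hence there are bijections \(b_0,b_1\colon R_n\times\kappa\to S_n\) such that
\[
        b_0\bigl((z,z'),\xi\bigr)\in\{z\}\times\kappa,
        \qquad
        b_1\bigl((z,z'),\xi\bigr)\in\{z'\}\times\kappa .
\]
The permutation \(b_1b_0^{-1}\) of \(S_n\) extends to a homeomorphism of \(\beta S_n\). Its product with the identity of \(H'\) is a homeomorphism \(g_n\) of \(Y_n\). For every \(y\) in the dense set \(S_n\times H'\) we have \((e_n(y),e_ng_n(y))\in R_n\). Two clopen sets which agree on a dense set are equal, so \eqref{eq:relation} yields
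\begin{equation}\label{eq:match}
        g_n^{-1}\bigl[e_n^{-1}[C]\bigr]=e_n^{-1}\bigl[h^{-1}[C]\bigr]
        \qquad\text{for all but finitely many }n .
\end{equation}

Let \(g\) be \(h\) on \(Z\) and \(g_n\) on \(Y_n\). It is a bijection with \(pg=p\). The preimage of a clopen subset of \(Y_n\) is again such a set. The preimage of a set \eqref{eq:basic} meets every \(Y_n\) in a clopen set, and by \eqref{eq:match} it agrees with \(e^{-1}[h^{-1}[C]]\) outside finitely many \(Y_n\). It is therefore open. Thus \(g\) is continuous, and by compactness it is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A homeomorphism of the clopen set \(Y_n\) extends by the identity to \(Y\), and \(Y_n\) is homogeneous. Together with Proposition~\ref{prop:transitive} and Lemma~\ref{lem:extend}, this shows that \(p\) is fibre-transitive.

Let \(\rho_\gamma(y)\) be the \(\beta\omega\)-coordinate of the point \(e(y)(\{\gamma\},0)\in F\). The map \(\rho_\gamma\) is continuous. Suppose that \(y\in Y_n\), \(n\in a_\gamma\), and \(\rho_\gamma(y)\neq n\). Then \(e(y)(\{\gamma\},0)\notin D_n\), so \(\gamma\in N_n(e(y))\). Since \(e(y)\in Z_n\), there is at most one such \(\gamma\) by \eqref{eq:Zn}.
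\end{proof}

\section{The inverse limit and the Grothendieck property}\label{sec:limit}

Fix a compactum \(L\). It is a continuous image of an infinite Stone space. By Proposition~\ref{prop:factor}, it is therefore an image of an infinite homogeneous Stone space \(K_0\).

We define Stone spaces \(K_\xi\) for \(\xi\leqslant\omega_1\). Given \(K_\xi\), let \(\mathcal R_\xi\) be the set of all continuous maps \(K_\xi\to\omega+1\), and put
\begin{equation}\label{eq:successor}
        K_{\xi+1}=\bigl\{(x,(y_r)_r)\in K_\xi\times Y^{\mathcal R_\xi}:
        p(y_r)=r(x)\text{ for every }r\in\mathcal R_\xi\bigr\}.
\end{equation}
The bonding map is the projection onto \(K_\xi\); it is surjective because \(p\) is. At limit ordinals take inverse limits. Let \(K=K_{\omega_1}\), with projections \(\pi_\xi\colon K\to K_\xi\). These projections are surjective, so \(K\) is infinite and maps onto \(L\).

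\begin{lemma}\label{lem:homogeneous}
The space \(K\) is homogeneous.
\end{lemma}

\begin{proof}
Let \(u,v\in K\). We construct homeomorphisms \(h_\xi\) of \(K_\xi\) which commute with the bonding maps and satisfy \(h_\xi(\pi_\xi u)=\pi_\xi v\). The map \(h_0\) exists because \(K_0\) is homogeneous. At a limit ordinal, take the inverse limit of the earlier maps.

Suppose that \(h=h_\xi\) has been chosen, and write
\[
        \pi_{\xi+1}u=(\pi_\xi u,(u_r)_r),
        \qquad
        \pi_{\xi+1}v=(\pi_\xi v,(v_r)_r).
\]
For \(r\in\mathcal R_\xi\) we have \(p(u_{rh})=rh(\pi_\xi u)=r(\pi_\xi v)=p(v_r)\). Fibre-transitivity gives a homeomorphism \(g_r\) of \(Y\) with \(pg_r=p\) and \(g_r(u_{rh})=v_r\). Set
\[
        h_{\xi+1}\bigl(x,(y_r)_r\bigr)=\bigl(h(x),(g_r(y_{rh}))_r\bigr).
\]
As \(r\mapsto rh\) permutes \(\mathcal R_\xi\), this formula defines a homeomorphism of \(K_\xi\times Y^{\mathcal R_\xi}\). It maps \(K_{\xi+1}\) onto itself, because \(p(g_r(y_{rh}))=r(h(x))\) if and only if \(p(y_{rh})=(rh)(x)\). It covers \(h\) and sends \(\pi_{\xi+1}u\) to \(\pi_{\xi+1}v\). Finally, \(h_{\omega_1}(u)=v\).
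\end{proof}

The next lemma replaces the separation properties of \(F\)-spaces. Avoiding a given measure by discarding countably many members of an almost disjoint family is a standard device in this subject; compare \cite{Haydon,Schachermayer}.

\begin{lemma}\label{lem:ae}
Let \((U_n)_{n\in\omega}\) be pairwise disjoint clopen subsets of \(K\), and let \(\lambda\) be a finite positive Radon measure on \(K\). There are \(\gamma<\omega_1\) and a continuous map \(\rho\colon K\to\beta\omega\) such that
\[
        \rho=n\quad\lambda\text{-almost everywhere on }U_n
        \qquad(n\in a_\gamma).
\]
\end{lemma}

\begin{proof}
By compactness, every clopen subset of \(K\) is the preimage of a clopen subset of some countable stage. Hence there are \(\xi<\omega_1\) and clopen sets \(U'_n\subseteq K_\xi\) with \(U_n=\pi_\xi^{-1}[U'_n]\) for all \(n\). These sets are pairwise disjoint because \(\pi_\xi\) is surjective. Let \(r\) equal \(n\) on \(U'_n\) and \(\infty\) elsewhere. Then \(r\in\mathcal R_\xi\).

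Let \(q\colon K\to Y\) be \(\pi_{\xi+1}\) followed by the \(r\)-th coordinate in \eqref{eq:successor}. Thus \(q[U_n]\subseteq p^{-1}(n)\). For \(n\in a_\gamma\) put
\[
        B_{n,\gamma}=\{x\in U_n:\rho_\gamma(q(x))\neq n\}.
\]
For fixed \(n\), these clopen sets are pairwise disjoint by Theorem~\ref{thm:C}, so only countably many of them have positive measure. Consequently there is \(\gamma<\omega_1\) with \(\lambda(B_{n,\gamma})=0\) for every \(n\in a_\gamma\). Take \(\rho=\rho_\gamma q\).
\end{proof}

For a compactum \(X\), let \(M(X)=C(X)^*\) be the space of signed Radon measures. We use two classical theorems.
\begin{itemize}[leftmargin=2.6em]
\item[(G)] A bounded set \(\mathcal M\subseteq M(X)\) is relatively weakly compact if and only if \(\sup_{\mu\in\mathcal M}|\mu(O_n)|\to0\) for every sequence \((O_n)\) of pairwise disjoint open sets \cite{Grothendieck}.
\item[(R)] An operator on \(\ell_\infty\) which is not weakly compact is an isomorphism on a subspace isomorphic to \(\ell_\infty\) \cite{Rosenthal}.
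\end{itemize}

Lemma~\ref{lem:ae} gives no control of \(\rho\) outside the sets \(U_n\). For signed measures, the mass lying there might cancel the mass that we have separated. We prevent this by choosing the disjoint sets to carry nearly as much mass as any disjoint sequence can.

\begin{proposition}\label{prop:detect}
Let \(\mathcal M\subseteq M(K)\) be bounded and not relatively weakly compact. There is a continuous map \(\rho\colon K\to\beta\omega\) such that \(\{\rho_*\mu:\mu\in\mathcal M\}\) is not relatively weakly compact in \(M(\beta\omega)\).
\end{proposition}

\begin{proof}
Let
\[
        \eta=\sup\,\limsup_{n\to\infty}|\sigma_n|(O_n),
\]
where the supremum is over all sequences \((\sigma_n)\) in \(\mathcal M\) and all sequences \((O_n)\) of pairwise disjoint clopen subsets of \(K\). Since \(\mathcal M\) is bounded, \(\eta\) is finite. By (G), regularity, and zero-dimensionality, \(\eta>0\). Choose such sequences with \(|\sigma_n|(O_n)>3\eta/4\) for every \(n\). The Hahn decomposition and regularity give a clopen partition \(O_n=U_{2n}\cup U_{2n+1}\) with
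\begin{equation}\label{eq:signs}
        \sigma_n(U_{2n})-\sigma_n(U_{2n+1})>\tfrac34\eta .
\end{equation}

Apply Lemma~\ref{lem:ae} to \((U_m)_{m\in\omega}\) and \(\lambda=\sum_n2^{-n}|\sigma_n|\), obtaining \(\gamma\) and \(\rho\). By the choice of \(a_\gamma\), the set \(A=\{n:2n,2n+1\in a_\gamma\}\) is infinite. Put
\[
        V_m=\rho^{-1}(m),
        \qquad
        W_n=V_{2n}\cup V_{2n+1}.
\]
The sets \(W_n\) are clopen and pairwise disjoint, so the definition of \(\eta\) gives
\begin{equation}\label{eq:maximal}
        \limsup_{n\to\infty}|\sigma_n|(W_n)\leqslant\eta .
\end{equation}

Let \(n\in A\). Up to \(|\sigma_n|\)-null sets we have \(V_{2n}\cap O_n=U_{2n}\), \(V_{2n+1}\cap O_n=U_{2n+1}\), and \(O_n\subseteq W_n\). Hence, by \eqref{eq:signs},
\begin{align*}
        \sigma_n(V_{2n})-\sigma_n(V_{2n+1})
        &\geqslant\sigma_n(U_{2n})-\sigma_n(U_{2n+1})-|\sigma_n|(W_n\setminus O_n)\\
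        &>\tfrac34\eta-\bigl(|\sigma_n|(W_n)-\tfrac34\eta\bigr).
\end{align*}
By \eqref{eq:maximal}, the right-hand side exceeds \(\eta/4\) for all large \(n\in A\). For those \(n\),
\[
        (\rho_*\sigma_n)(\{2n\})-(\rho_*\sigma_n)(\{2n+1\})>\eta/4 .
\]
The singletons \(\{m\}\) are pairwise disjoint open subsets of \(\beta\omega\), so (G) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
In view of Lemma~\ref{lem:homogeneous}, it remains to prove (i) and (ii).

(i) Let \(T\colon C(K)\to E\) be an operator which is not weakly compact. By Gantmacher's theorem, the image \(\mathcal M\) of the unit ball of \(E^*\) under \(T^*\) is not relatively weakly compact. Take \(\rho\) from Proposition~\ref{prop:detect}, and define \(J\colon C(\beta\omega)\to C(K)\) by \(Jf=f\circ\rho\). Since \(J^*=\rho_*\), the operator \(TJ\) on \(C(\beta\omega)=\ell_\infty\) is not weakly compact. By (R), there are a subspace \(E_0\) isomorphic to \(\ell_\infty\) and \(c>0\) such that
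\[
        \|T\|\,\|Jf\|\geqslant\|TJf\|\geqslant c\|f\|\geqslant c\|Jf\|
        \qquad(f\in E_0).
\]
Thus \(J[E_0]\) is isomorphic to \(\ell_\infty\), and \(T\) is an isomorphism on it.

In particular, every operator \(C(K)\to c_0\) is weakly compact. A weak-star null sequence \((\mu_n)\) in \(M(K)\) defines such an operator by \(f\mapsto(\mu_n(f))_n\). The sequence is therefore relatively weakly compact, and hence weakly null. So \(C(K)\) is Grothendieck.

(ii) Let \(S\subseteq K\) be infinite. Choose pairwise disjoint clopen sets \(U_n\) and points \(x_n\in S\cap U_n\). Lemma~\ref{lem:ae}, applied with \(\lambda=\sum_n2^{-n}\delta_{x_n}\), gives \(\gamma\) and \(\rho\) with \(\rho(x_n)=n\) for \(n\in a_\gamma\). Let \(j\colon\overline{a_\gamma}\to K\) be the continuous extension of \(n\mapsto x_n\). Then \(\rho j\) is the identity of \(\overline{a_\gamma}\). Hence \(j\) is a homeomorphism of \(\overline{a_\gamma}\cong\beta\omega\) onto the closure of \(\{x_n:n\in a_\gamma\}\). If \(\theta\) retracts \(\beta\omega\) onto its clopen subset \(\overline{a_\gamma}\), then \(j\theta\rho\) retracts \(K\) onto that closure.
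\end{proof}

\section{Homogeneity and separable injectivity}\label{sec:injective}

In this section \(K\) is an arbitrary infinite homogeneous compactum; nothing from the construction above is used. Recall that the points of a countable discrete subspace of a regular space have pairwise disjoint open neighbourhoods.

The first lemma is Frol\'ik's argument \cite{Frolik}, in the form we need. It uses Kunen's theorem \cite{Kunen1972} that there are two free ultrafilters on \(\omega\), neither of which is the image of the other under a map \(\omega\to\omega\).

\begin{lemma}\label{lem:frolik}
Every point of \(K\) lies in the closures of two disjoint sets whose union is countable and discrete.
\end{lemma}

\begin{proof}
By homogeneity it suffices to find one such point. Suppose that there is none. Then disjoint subsets of a countable discrete set \(D\subseteq K\) have disjoint closures, so \(\overline D\) is canonically homeomorphic to \(\beta D\).

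Let \(\mathcal U\) and \(\mathcal V\) be Kunen's ultrafilters. The space \(K\) contains an infinite discrete set. By homogeneity, there are therefore injective sequences \((d_n)\) and \((d'_m)\), with discrete ranges \(D\) and \(D'\), such that
\[
        x=\lim_{n\to\mathcal U}d_n=\lim_{m\to\mathcal V}d'_m
\]
for some \(x\in K\). The sets \(D\setminus\overline{D'}\) and \(D'\setminus\overline D\) are disjoint and have discrete union, so \(x\) is outside the closure of one of them. By symmetry, assume that this is the second. Then \(M=\{m:d'_m\in\overline D\}\in\mathcal V\).

Identify \(\overline D\) with \(\beta\omega\) so that \(d_n=n\), and hence \(x=\mathcal U\). Choose pairwise disjoint sets \(A_m\subseteq\omega\), \(m\in M\), with \(d'_m\in\overline{A_m}\). Let \(f\colon\omega\to\omega\) equal \(m\) on \(A_m\). Its continuous extension to \(\beta\omega\) sends \(d'_m\) to \(m\), and therefore sends \(\mathcal U\) to \(\mathcal V\). This is a contradiction.
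\end{proof}

We now iterate this configuration. The resulting norm estimate follows the method used by Amir \cite{Amir} and Ditor \cite{Ditor} for projections onto spaces of continuous functions.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let \(\Sigma\) be the tree of finite sequences from \(\omega\times\{0,1\}\). Using Lemma~\ref{lem:frolik} recursively, choose points \(x_s\) and open sets \(U_s\ni x_s\), \(s\in\Sigma\), such that for every \(s\):
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item the sets \(U_{s^\frown(n,i)}\) are pairwise disjoint subsets of \(U_s\);
\item \(x_s\) lies in the closure of \(\{x_{s^\frown(n,i)}:n\in\omega\}\) for both \(i=0\) and \(i=1\).
\end{enumerate}
Indeed, take the two sets which the lemma provides for \(x_s\) and intersect them with \(U_s\). Neither contains \(x_s\), since their union is discrete, so both remain infinite. Enumerate them and separate their points by disjoint open subsets of \(U_s\).

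Choose continuous functions \(f_s\colon K\to[0,1]\) with \(f_s(x_s)=1\) which vanish outside \(U_s\). Form the pointwise sums
\[
        g_{s,i}=\sum_{n\in\omega}f_{s^\frown(n,i)}\in\ell_\infty(K).
\]
Let \(E\) be the closed linear span of the \(f_s\), and let \(\widetilde E\subseteq\ell_\infty(K)\) be the closed linear span of \(E\) and the \(g_{s,i}\). The space \(\widetilde E\) is separable. Suppose that the inclusion \(E\to C(K)\) extends to an operator \(T\colon\widetilde E\to C(K)\).

We claim that for every \(N\in\omega\) there are \(s\in\Sigma\) and \(k\in\widetilde E\) with
\begin{equation}\label{eq:growth}
        \|k\|\leqslant1,
        \qquad
        k=0\text{ on }U_s,
        \qquad
        (Tk)(x_s)\geqslant N/2 .
\end{equation}
For \(N=0\) take \(k=0\). Given \(s\) and \(k\) for \(N\), choose \(i\in\{0,1\}\) with \(T(g_{s,1-i}-g_{s,i})(x_s)\geqslant0\), and put
\[
        k'=k+g_{s,1-i}-g_{s,i}.
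\]
Then \((Tk')(x_s)\geqslant N/2\). Since \(Tk'\) is continuous, (b) gives \(t=s^\frown(n,i)\) with \((Tk')(x_t)>(N-1)/2\). Let \(k''=k'+f_t\). As \(Tf_t=f_t\), we have \((Tk'')(x_t)>(N+1)/2\).

Outside \(U_s\), the function \(k''\) equals \(k\). Inside \(U_s\), it is by (a) a sum of disjointly supported functions \(\pm f_{t'}\), where \(t'\) ranges over the immediate successors of \(s\) other than \(t\). Hence \(\|k''\|\leqslant1\) and \(k''=0\) on \(U_t\). This proves \eqref{eq:growth} for \(N+1\).

The claim contradicts the boundedness of \(T\). Thus \(C(K)\) is not separably injective. The final assertion of the theorem follows, because complemented subspaces of \(C(S)\) are separably injective when \(S\) is a compact \(F\)-space.
\end{proof}

\section{Comments and open questions}

Theorems~\ref{thm:A} and~\ref{thm:B} separate two properties which the spaces \(C(S)\) have in common when \(S\) is extremally disconnected. Their behaviour with respect to weak compactness is compatible with homogeneity, while their extension property is not, even for separable domains. The topological counterpart is equally close. In the space of Theorem~\ref{thm:A}, every infinite set contains an infinite discrete set with closure \(\beta\omega\). By Lemma~\ref{lem:frolik}, no infinite homogeneous compactum can have this closure for all of its countably infinite discrete subsets.

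Our compactum is the opposite of Talagrand's with regard to copies of \(\beta\omega\). Known cardinal inequalities show that, under CH, this cannot be avoided for small spaces.

\begin{remark}\label{rem:CH}
Assume CH, and let \(K\) be an infinite homogeneous compactum of density at most \(\mathfrak c\) which contains no copy of \(\beta\omega\). Then \(K\) does not map onto \([0,1]^{\omega_1}\), so by \v{S}apirovski\u{\i}'s theorem it has a point of countable \(\pi\)-character \cite{Juhasz}. The inequality \(|K|\leqslant d(K)^{\pi\chi(K)}\) for homogeneous spaces \cite{Ridderbos} gives \(|K|\leqslant\mathfrak c<2^{\omega_1}\). By the \v{C}ech--Posp\'i\v{s}il theorem \cite{Juhasz}, some point has countable character. That point is not isolated, so it is the limit of a non-trivial sequence. Consequently, under CH no realisation of Talagrand's construction is homogeneous. We do not decide the question from \cite{KK1} whether some realisation has 2DCP.
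\end{remark}

The following questions remain.

\begin{problem}
Is it consistent that there is an infinite homogeneous compactum \(K\) such that \(C(K)\) is Grothendieck and has no quotient isomorphic to \(\ell_\infty\)?
\end{problem}

\begin{problem}
Is there, in ZFC, an infinite homogeneous Stone space whose algebra of clopen sets has the Nikodym property?
\end{problem}

The proof of Proposition~\ref{prop:detect} depends on the finiteness of \(\eta\), and gives no information about unbounded sequences of measures.

\begin{problem}
Can an infinite homogeneous compactum with the Grothendieck property satisfy the countable chain condition? Can it be a compact right topological group?
\end{problem}

\end{document}
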